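\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\bg}{\mathbf\Gamma}
\newcommand{\bbg}{\bar{\mathbf\Gamma}}
\newcommand{\hG}{\widehat G}
\newcommand{\hQ}{\widehat{\mathcal Q}}
\newcommand{\tY}{\widetilde Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Cluster structures related to Poisson duals of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected simple complex algebraic group and $\pi^\dagger_{\bbg}$ the dual Poisson structure on $G$ attached to a Belavin--Drinfeld quadruple $\bbg$. For $G=\SL_n$, Gekhtman and Voloshyn constructed a complete generalized cluster structure compatible with $\pi^\dagger_{\bbg}$. We prove that no such structure exists in any other Lie type, for any $\bbg$. This settles the Gekhtman--Shapiro--Vainshtein conjecture for Poisson duals. The same obstruction disproves the other two parts of the conjecture: for Drinfeld doubles outside type $A$, and for a Belavin--Drinfeld bracket on $\SL_8$. We then prove a corrected statement for all $G$ and all $\bbg$: the variety $G\times^{N_-}B_-$ carries a complete cluster structure compatible with a lift of $\pi^\dagger_{\bbg}$.
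\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
Throughout, $G$ is a simply connected simple complex algebraic group of rank $\ell$, with opposite Borel subgroups $B_\pm=HN_\pm$, simple roots $\Pi$ and Weyl group $W$. A Belavin--Drinfeld (BD) quadruple $\bbg=(\bg,r_0)$ consists of a triple $\bg=(\Gamma_1,\Gamma_2,\gamma)$, where $\gamma:\Gamma_1\to\Gamma_2$ is a nilpotent isometry between subsets of $\Pi$, and of a continuous parameter $r_0$. It determines a classical $r$-matrix \cite{BD}. A pair of quadruples defines Poisson structures $\pi_{(\bbg^r,\bbg^c)}$ on $G$ and $\pi^D_{(\bbg^r,\bbg^c)}$ on the double $D(G)=G\times G$. The map $(X,X')\mapsto X^{-1}X'$ pushes the latter to a Poisson structure $\pi^\dagger_{\bbg^c}$ on $G$, which models the dual Poisson--Lie group.

A generalized cluster structure on a Poisson variety $Y$ is \emph{complete} if its upper cluster algebra is $\C[Y]$. It is \emph{compatible} if every extended cluster is log-canonical, that is, $\{x_i,x_j\}=\omega_{ij}x_ix_j$ with $\omega_{ij}\in\C$.

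\paragraph{The GSV conjecture.} The conjecture originates in the work of M.~Gekhtman, M.~Shapiro and A.~Vainshtein \cite{GSV12}. In the form given in \cite{GV}, it predicts a complete compatible generalized cluster structure on each of
\[
(G,\pi_{(\bbg^r,\bbg^c)}),\qquad (D(G),\pi^D_{(\bbg^r,\bbg^c)}),\qquad (G,\pi^\dagger_{\bbg^c}),
\]
for all $G$ and all BD data. The principal known cases are the following.
\begin{enumerate}[1)]
\item On $G$, it holds for trivial data in all types \cite{GSV12,QY}, and for aperiodic pairs on $\SL_n$ \cite{GSV23} and $\mathrm{Sp}_{2n}$ \cite{ES}. A non-aperiodic family on $\SL_n$ is treated in \cite{GSV26}. See \cite{LV} for a recent account of what is expected.
\item On $D(\SL_n)$, it holds for aperiodic oriented pairs \cite{GSV18,Vo}.
\item On $(\SL_n,\pi^\dagger_{\bbg})$, it holds for trivial data \cite{GSV18} and, by the main theorem of M.~Gekhtman and D.~Voloshyn \cite[Theorem~1.6]{GV}, for all $\bbg$. The other Lie types are left open in \cite{GV}, for lack of an analogue of their $\varphi$-functions.
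\end{enumerate}
We show that no such analogue can exist, and that each of the three parts of the conjecture is false. We also extend the theorem of \cite{GV} to all types, after replacing $G$ with a torus bundle over its Grothendieck--Springer resolution.

\paragraph{The approach.} A regular semisimple conjugacy class has Picard group $X^*(H)$, and monodromy acts on it through $W$. A complete compatible cluster structure would give a set of $\ell+1$ divisors that generate this group and are permuted by $W$. This is possible only if $W$ is a symmetric group. For $\SL_n$ these divisors come from the $n$ linear factors of the generalized exchange polynomial of \cite{GV}. In the positive direction, we show that in the generically symplectic case a single log-canonical open torus already produces a complete cluster structure.

\paragraph{Connection to earlier work.} Class groups of cluster algebras were expressed through factors of exchange polynomials in \cite{GLS,Po}. The $W$-lattice $X^*(H)$ was used in \cite{CKPR} as an obstruction to rationality, and through that work in Premet's counterexamples to the Gelfand--Kirillov conjecture \cite{Pr}. Our obstruction is of the same nature, but it also covers types $C$ and $G_2$. For trivial BD data, the Grothendieck--Springer resolution was given a Poisson structure in \cite{EL} and related to the open double Bruhat cell in \cite{SS}, and L.~Shen \cite{Sh} described the dual group by Weyl invariants in a cluster Poisson algebra. Proposition~\ref{p:crit} is a Poisson converse to the blow-up description of cluster varieties in \cite{GHK}; a different passage from Poisson to cluster algebras is in \cite{GY}. The map $\mathcal Q$ below is due to \cite{GV}.

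\paragraph{Organization of the paper.} Section~\ref{s:con} describes the new variety and its initial chart, and Section~\ref{s:res} states the results. Section~\ref{s:back} contains background. We prove the negative results in Section~\ref{s:obs}, the cluster criterion in Section~\ref{s:crit}, and the corrected conjecture in Section~\ref{s:pos}.

\subsection{Construction of $\hG$ and of its initial chart}\label{s:con}
\paragraph{The variety.} Write $b_0\in H$ for the Cartan part of $b\in B_\pm$. Let $\hG=G\times^{N_-}B_-$ be the quotient of $G\times B_-$ by $(g,b)\sim(gn,n^{-1}bn)$, $n\in N_-$, and set
\[
\Phi[g,b]:=gbg^{-1}\in G,\qquad \tau[g,b]:=b_0\in H.
\]
It is a smooth quasi-affine variety of dimension $\dim G+\ell$, fibered in affine spaces over $G/N_-\times H$. Hence $\Pic\hG=0$, and its units are the constant multiples of the characters $\tau^\lambda$.

\paragraph{Toric action.} Let $H_{\bg}\subset H$ be the largest subtorus on which $\alpha=\gamma(\alpha)$ for all $\alpha\in\Gamma_1$. Its dimension is $k_{\bg}:=|\Pi\setminus\Gamma_1|$. We let $H_{\bg}\times H$ act by $(k,h)\cdot[g,b]=[kgh^{-1},hbh^{-1}]$. The quotient $\widetilde G=\hG/H$ is the Grothendieck--Springer resolution. It is well known that $\C[\widetilde G]=\C[G]\otimes_{\C[H]^W}\C[H]$, so $\C[G]$ is recovered as $(\C[\hG]^H)^W$.

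\paragraph{The chart.} The points $[g,b]$ with $g\in B_+$ form an open subset of $\hG$. The functions $X:=bg^{-1}$ and $\tau$ identify it with $B_-B_+\times H$. Fix a reduced word $(i_1,\dots,i_N)$ and a representative $\bar w_0$ of the longest element of $W$, and let $\mathsf x_i,\mathsf y_i$ be the positive and negative simple root subgroups. Let $V_0$ be the subset where
\begin{equation}\label{e:chart}
X=y\,h\,e\,\bar w_0,\qquad y=\mathsf y_{i_1}(t'_1)\cdots\mathsf y_{i_N}(t'_N),\quad e=\mathsf x_{i_1}(t_1)\cdots\mathsf x_{i_N}(t_N),
\end{equation}
with $h\in H$ and $t_j,t_j'\in\C^*$. By \cite[Theorem~1.2]{FZ}, these $X$ form an open torus in $G$, contained in $B_-B_+\cap B_+B_-$. So $V_0$ is an open torus in $\hG$, and $\Phi(V_0)\subset B_+B_-$ because $\Phi=gX$.

Let $\tilde\gamma:N_+\to N_+$ and $\tilde\gamma^*:N_-\to N_-$ be the nilpotent homomorphisms induced by $\gamma$ and $\gamma^{-1}$. For $U=cm$ with $c\in B_+$, $m\in N_-$, set
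\[
\rho(U):=\tilde\gamma^*(m)\,(\tilde\gamma^*)^2(m)\cdots,\qquad \mathcal Q(U):=\rho(U)^{-1}U\rho(U).
\]
We lift $\mathcal Q$ to $\hG_0:=\Phi^{-1}(B_+B_-)$ by $\hQ[g,b]:=[\rho(gbg^{-1})^{-1}g,b]$, and set $V_{\bg}:=\hQ(V_0)$.

\paragraph{Initial extended cluster.} It consists of the functions $\tau^{\varpi_i}$, where $\varpi_i$ are the fundamental weights, and of equations of the irreducible components of $\hG\setminus V_{\bg}$, all suitably scaled. The exchange matrix is read off from the Poisson bracket as in Section~\ref{s:crit}. Only the $\tau^{\varpi_i}$ are inverted in the ground ring.

\subsection{Main results}\label{s:res}
A \emph{log-canonical chart} of a Poisson variety is a Zariski open subset isomorphic to a torus whose coordinates are log-canonical.

\begin{theorem}\label{t:dual}
For any BD quadruple $\bbg$ of $G$, the following are equivalent:
\begin{enumerate}[1)]
\item $(G,\pi^\dagger_{\bbg})$ has a complete compatible generalized cluster structure;
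\item $(G,\pi^\dagger_{\bbg})$ has a log-canonical chart;
\item $G$ is of type $A$.
\end{enumerate}
If $G$ is not of type $A$, $C$ or $G_2$, then $\C(G)$ is not even generated by $\dim G$ log-canonical rational functions.
\end{theorem}

The implication 3)$\Rightarrow$1) is \cite[Theorem~1.6]{GV}. We do not know whether the last assertion holds in types $C$ and $G_2$.

\begin{theorem}\label{t:other}
The following Poisson varieties have no log-canonical chart, and hence no complete compatible generalized cluster structure:
\begin{enumerate}[1)]
\item $(D(G),\pi^D_{(\bbg^r,\bbg^c)})$, for any $G$ not of type $A$ and any pair of BD quadruples;
\item $(\SL_8,\pi_{(\bbg^r,\bbg^c)})$, for any $r_0^r,r_0^c$ and the non-aperiodic pair of triples
\[
\gamma_r:(1,2,3)\mapsto(5,6,7),\qquad \gamma_c:(5,6,7)\mapsto(3,2,1).
\]
\end{enumerate}
\end{theorem}

The four properties established for $\SL_n$ in \cite{GV} hold on $\hG$ in every type, with ordinary exchange relations.

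\begin{theorem}\label{t:pos}
For any $G$ and any BD quadruple $\bbg$, there is a generically symplectic Poisson structure $\hat\pi_{\bbg}$ on $\hG$ such that $\Phi:(\hG,\hat\pi_{\bbg})\to(G,\pi^\dagger_{\bbg})$ is Poisson. There is a cluster structure of geometric type on $\hG$ with the following properties:
\begin{enumerate}[1)]
\item It has $k_{\bg}+\ell$ frozen variables, and its exchange matrix has full rank;
\item It is complete, the initial variables other than the $\tau^{\varpi_i}$ are irreducible, and the initial cluster variables are coprime with their mutations;
\item The action of $H_{\bg}\times H$ induces a global toric action of rank $k_{\bg}+\ell$;
\item It is compatible with $\hat\pi_{\bbg}$.
\end{enumerate}
\end{theorem}

We deduce Theorem~\ref{t:pos} from a general criterion.

\begin{proposition}\label{p:crit}
Let $Y$ be a smooth irreducible Poisson variety with $\Pic Y=0$, and let $V$ be a log-canonical chart on which the bracket is nondegenerate. Then $Y$ has a complete compatible cluster structure of geometric type and full rank, whose initial extended cluster is a coordinate system on $V$.
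\end{proposition}

\section{Background}\label{s:back}
\subsection{Poisson geometry}
\paragraph{Belavin--Drinfeld data.} We follow the conventions of \cite[Section~2.1]{GV}. Fix a nondegenerate invariant form on $\g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$. The map $\gamma$ induces an isomorphism $\g_{\Gamma_1}\to\g_{\Gamma_2}$ of the semisimple subalgebras generated by $\Gamma_1$ and $\Gamma_2$. We extend it by zero on $\g_{\Gamma_1}^\perp$ and write $\gamma^*$ for its adjoint. Set
\[
R_+=\tfrac1{1-\gamma}\pi_>-\tfrac{\gamma^*}{1-\gamma^*}\pi_<+R_0\pi_0,\qquad R_-=R_+-1,
\]
where $\pi_>,\pi_<,\pi_0$ project onto $\mathfrak n_+,\mathfrak n_-,\mathfrak h$, and $R_0$ is the operator of $r_0$.

Equip $\mathfrak d=\g\oplus\g$ with the form $\langle a,a'\rangle_{\mathfrak d}=\langle a_+,a'_+\rangle-\langle a_-,a'_-\rangle$. The subalgebra $\g^*=\{(R_+\xi,R_-\xi)\}$ is an isotropic complement to the diagonal. It is spanned by the pairs
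\begin{equation}\label{e:span}
(\xi,\gamma\xi)\ \ (\xi\in\mathfrak n_+),\qquad(\gamma^*\xi,\xi)\ \ (\xi\in\mathfrak n_-),\qquad(R_+\xi,R_-\xi)\ \ (\xi\in\mathfrak h),
\end{equation}
and it contains $(\xi,\gamma\xi)$ for all $\xi\in\g_{\Gamma_1}$. Let $G^*\subset G\times G$ be the corresponding connected subgroup.

\paragraph{Hamiltonian vector fields.} Write $v_f=\{f,\cdot\}$. Gradients are defined by $\langle\nabla^Lf,\xi\rangle=df(U\xi)$ and $\langle\nabla^Rf,\xi\rangle=df(\xi U)$, so that $U\nabla^Lf=\nabla^Rf\,U$. For $a\in\mathfrak d$ put $a\cdot U:=Ua_--a_+U\in T_UG$. With $z:=\nabla^Lf-\nabla^Rf$, the structure $\pi^\dagger_{\bbg}$ is given by
\begin{equation}\label{e:dag}
v_f=(R_+z,R_-z)\cdot U=(\xi,\xi)\cdot U,\qquad \xi:=R_+z+\nabla^Rf=R_-z+\nabla^Lf.
\end{equation}
Let $G^\dagger$ be the open set where $\g^*\to T_UG$ is bijective. It is the $G^*$-orbit of $1$, that is, the set of all $u_+^{-1}u_-$ with $(u_+,u_-)\in G^*$. By \eqref{e:dag}, a rational function is a Casimir if and only if $z=0$, that is, if and only if it is a class function.

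The structure $\pi_{(\bbg^r,\bbg^c)}$ is given, for either choice of sign, by
\begin{equation}\label{e:pair}
v_f=X\,R^c_\pm(\nabla^Lf)-R^r_\pm(\nabla^Rf)\,X.
\end{equation}
The structure $\pi^D$ is given by the same formula on $D(G)$, with $R_+$ and $R_-$ replaced by the projection onto $\g^*$ and minus the projection onto the diagonal. So its Hamiltonian fields are tangent to the double cosets of the diagonal subgroup.

\paragraph{Poisson divisors.} A prime divisor is \emph{Poisson} if all Hamiltonian fields are tangent to it. By the Leibniz rule, the zeros and poles of a rational Casimir are Poisson divisors.

\begin{lemma}\label{l:torus}
Let $\Lambda$ be a lattice, and let $\{x^m,x^{m'}\}=\Omega(m,m')x^{m+m'}$ on $\C[\Lambda]$. Let $\Lambda_0$ be the radical of $\Omega$; it is a direct summand of $\Lambda$. Then every Poisson ideal is generated by its intersection with $\C[\Lambda_0]$, and the field of Casimirs is $\C(\Lambda_0)$.
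\end{lemma}
\begin{proof}
The derivations $x^{-m}\{x^m,\cdot\}$ are diagonal on monomials, with joint eigenspaces $x^m\C[\Lambda_0]$. A Poisson ideal is stable under them, which gives the first claim. Applying it to the zeros and poles of a Casimir, we write the Casimir as $x^m$ times an element of $\C(\Lambda_0)$. Then $m\in\Lambda_0$.
\end{proof}

\subsection{Cluster structures}
We refer to \cite[Section~2.2]{GV} for generalized cluster structures. For the negative results we need only the following observation.

\begin{lemma}\label{l:chart}
An affine Poisson variety $Y$ with a complete compatible generalized cluster structure has a log-canonical chart.
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_d$ be an extended cluster. By the Laurent phenomenon and completeness, $x_i\in\C[Y]\subset\C[x_1^{\pm1},\dots,x_d^{\pm1}]$. So $\{x_1\cdots x_d\ne0\}$ is a torus with coordinates $x_i$.
\end{proof}

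An ordinary seed has an exchange matrix $\mathbf B$ with a row $b_i$ for each mutable index and a skew-symmetrizable principal part. Its exchange relations are $x_ix_i'=\prod_{b_{ij}>0}x_j^{b_{ij}}+\prod_{b_{ij}<0}x_j^{-b_{ij}}$. Put $y_i:=x^{b_i}$. Let $\mathcal L(\mathbf x)$ be the ring of Laurent polynomials in the mutable variables over the ground ring. We use three facts from \cite[Theorem~3.11, Propositions~2.5 and~2.6]{GSV18}.
\begin{enumerate}[(C1)]
\item If $\mathbf B$ has full rank, the upper cluster algebra is $\mathcal L(\mathbf x)\cap\bigcap_i\mathcal L(\mathbf x'_i)$, where $\mathbf x_i'$ are the adjacent clusters.
\item If $\mathbf x$ is log-canonical with matrix $\Omega$ and $\mathbf B\Omega=[\Delta\ 0]$ with $\Delta$ diagonal and invertible, then the cluster structure is compatible.
\item A torus action that rescales the $x_j$ and fixes all $y_i$ is a global toric action.
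\end{enumerate}

\section{An obstruction to log-canonical charts}\label{s:obs}
\subsection{A class group with a Galois action}
In this subsection $Y$ is a smooth irreducible Poisson variety with $\Pic Y=0$, and $Z$ is its field of Casimirs. Let $Y^\circ$ be the complement of finitely many Poisson divisors. Let $\nu:\tY^\circ\to Y^\circ$ be a connected \'etale Galois covering with group $W$. We assume that $L:=\C(\tY^\circ)$ is generated over $\C(Y)$ by elements algebraic over $Z$. Define the $W$-module
\[
\mathcal C:=\Q\otimes\big(\Pic\tY^\circ/\langle\text{prime divisors lying over Poisson divisors}\rangle\big).
\]

\begin{proposition}\label{p:perm}
If $Y$ has a log-canonical chart, then there are finite $W$-sets $S_i$ such that $\mathcal C\cong\bigoplus_i\Q[S_i]/\Q\sigma_i$, where $\sigma_i$ is the sum of the elements of $S_i$.
\end{proposition}
\begin{proof}
Let $V=\operatorname{Spec}\C[\Lambda]$ be the chart and write $\Lambda=\Lambda_0\oplus\Lambda_1$. By Lemma~\ref{l:torus}, $Z=\C(\Lambda_0)$, and the height one primes of $Z[\Lambda_1]$ are the non-Poisson prime divisors of $V$. Let $\hat Z$ be the algebraic closure of $Z$ in $L$. Then $L=\hat Z(\Lambda_1)$, and the integral closure of $Z[\Lambda_1]$ in $L$ is the Laurent polynomial ring $\mathcal R=\hat Z[\Lambda_1]$. So the height one primes of $\mathcal R$ are the prime divisors of $\tY^\circ$ over non-Poisson divisors that meet $V$.

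Let $E_1,\dots,E_k$ be the non-Poisson prime divisors in $Y\setminus V$, and let $S_i$ be the set of prime divisors over $E_i$. Since $\mathcal R$ is factorial, $\mathcal C$ is the quotient of $\bigoplus_i\Q[S_i]$ by the divisors of the units of $\mathcal R$. These units are the products of an element of $\hat Z^*$ and a monomial.

The valuation of a non-Poisson divisor is trivial on $Z$, so its extensions are trivial on $\hat Z$. Thus only monomials contribute, and their divisors are combinations of the $\nu^*E_i=\sigma_i$. Conversely, since $\Pic Y=0$, each $E_i$ is the divisor of a function. That function is a unit on $V$, hence a multiple of a monomial.
\end{proof}

\begin{corollary}\label{c:A}
Suppose that $W$ is an irreducible Weyl group and $\mathcal C$ is its reflection representation. If $Y$ has a log-canonical chart, then $W$ is of type $A$.
\end{corollary}
\begin{proof}
Let $\ell=\dim\mathcal C$. Since $\mathcal C$ is irreducible, exactly one $S_i$ has more than one element, and it has $\ell+1$ elements. Since $\mathcal C$ is faithful, $|W|\le(\ell+1)!$. Among irreducible Weyl groups of rank $\ell$, this holds only in type $A$.
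\end{proof}

The next two lemmas show that $\mathcal C\neq0$ in our examples, without a classification of the Poisson divisors.

\begin{lemma}\label{l:nonzero}
Suppose that $\nu$ extends to a morphism $\tY\to Y$, where $\tY$ is a smooth quasi-projective variety containing $\tY^\circ$ as a dense open subset, and that:
\begin{enumerate}[1)]
\item Every prime divisor in $\tY\setminus\tY^\circ$ has a principal multiple;
\item There is an irreducible $\Sigma\subset Y$, contained in no Poisson divisor that meets $Y^\circ$, such that the fiber of $\nu$ over a general point of $\Sigma$ contains a complete curve.
\end{enumerate}
Then $\mathcal C\ne0$.
\end{lemma}
\begin{proof}
Otherwise a multiple of an ample class on $\tY$ is represented by a divisor lying over finitely many Poisson divisors that meet $Y^\circ$. A general point of $\Sigma$ lies on none of them. The ample class then has degree zero on a complete curve over this point, which is impossible.
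\end{proof}

\begin{lemma}\label{l:local}
Let $\Sigma\subset Y$ be irreducible of codimension $3$, and let $\delta$ be a Casimir that vanishes to order exactly $2$ along $\Sigma$. Suppose that near a general $p\in\Sigma$ there are vector fields that are combinations of Hamiltonian fields with regular coefficients, are tangent to $\Sigma$, vanish at $p$, and whose linear parts act on the normal space $N_p$ as $\mathfrak{sl}_2$ in its adjoint representation. Then every Poisson divisor containing $\Sigma$ is a component of $\{\delta=0\}$.
\end{lemma}
\begin{proof}
Let $I$ be the ideal of $\Sigma$ in $\mathcal O_{Y,p}$, and let $f\in I$ be an equation of a Poisson divisor that is not a component of $\{\delta=0\}$. Then $f\notin(\delta)$. By Krull's intersection theorem, there is a largest $m\ge1$ such that $f=f'+u\delta$ with $f'\in I^m$. The leading form of $f'$ is not divisible by the leading form $\bar\delta$ of $\delta$. As $p$ is general, it gives a nonzero vector in
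\[
S^mN_p^*\big/\bar\delta\,S^{m-2}N_p^*.
\]
The quadratic form $\bar\delta$ is nonzero and $\mathfrak{sl}_2$-invariant, so this module is irreducible of dimension $2m+1>1$.

Each given field $v$ satisfies $v(\delta)=0$ and $v(f)=wf$ with $w$ regular. Hence $v(f')-wf'\in(\delta)\cap I^m=\delta I^{m-2}$, where $I^{-1}$ means $\mathcal O_{Y,p}$. Our vector therefore spans an invariant line, a contradiction.
\end{proof}

We compute linear parts by the following remark. Suppose a group acts on a variety and preserves a subvariety $\Sigma_0$. Consider a field whose value at $x$ is the infinitesimal action of an element $\xi(x)$, and suppose that $\xi(p)$ fixes $p\in\Sigma_0$. Then the linear part of the field acts on the normal space to $\Sigma_0$ as $\xi(p)$ does, since the variation of $\xi$ contributes only vectors tangent to the orbit. The same holds after pulling back by a submersion.

\subsection{Proofs of Theorem~\ref{t:dual} and of Part 1 of Theorem~\ref{t:other}}
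Let $Y$ be $(G,\pi^\dagger_{\bbg})$ or the double. Let $\mu:Y\to(G,\pi^\dagger)$ be the identity or the Poisson map $(X,X')\mapsto X^{-1}X'$. Then $Y\cong F\times G$, where $F$ is a point or $G$, and $\mu$ is the projection. In both cases $\Pic Y=0$, and Hamiltonian fields project to vectors tangent to conjugacy classes. In particular, class functions pull back to Casimirs.

\emph{The covering.} Let $\delta$ be the class function equal to $\prod_\alpha(1-\alpha)$ on $H$, the product being over all roots. Set $Y^\circ=\{\delta\ne0\}$ and $\tY=F\times\widetilde G$. The preimage of $Y^\circ$ is
\[
\tY^\circ\cong F\times G/H\times H^{\mathrm{reg}}.
\]
It is a Galois covering with group $W$. Its function field is generated over $\C(Y)$ by $\C(H)$, which is algebraic over the class functions.

The total space of the $H$-bundle $F\times G\times H^{\mathrm{reg}}\to\tY^\circ$ has trivial Picard group. So $X^*(H)\to\Pic\tY^\circ$ is onto, and it is $W$-equivariant. Thus $\mathcal C$ is either zero or the reflection representation.

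\emph{Nonvanishing of $\mathcal C$.} The map $\tau:\tY\to H$ is smooth with irreducible fibers, and $\tY^\circ=\tau^{-1}(H^{\mathrm{reg}})$. This gives condition~1) of Lemma~\ref{l:nonzero}.

Fix a simple root $\alpha$. Let $\Sigma_0\subset G$ be the closure of the set of conjugates of elements of $(\ker\alpha)^\circ$, and let $\Sigma=\mu^{-1}(\Sigma_0)$. A general $s\in(\ker\alpha)^\circ$ is central in the Levi subgroup of $\alpha$. So the fiber of $\widetilde G\to G$ over $s$ contains a projective line.

The centralizer of $s$ in $\g$ is $\mathfrak h+\mathfrak{sl}_2^\alpha$. The left-trivialized tangent space to $\Sigma_0$ at $s$ is $\operatorname{im}(\Ad_s^{-1}-1)+\ker d\alpha$, and its orthogonal complement is $\mathfrak{sl}_2^\alpha$. So $\Sigma$ has codimension $3$. The linear term of $\delta$ in the normal directions is $\mathfrak{sl}_2^\alpha$-invariant, hence zero. Restricting $\delta$ to $H$ shows that its order along $\Sigma$ is exactly $2$.

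Let $f$ vanish on $\Sigma_0$. The Hamiltonian field of $\mu^*f$ vanishes on $\Sigma$, because all Hamiltonian fields are tangent to $\Sigma$. It projects to the field \eqref{e:dag}. At $s$ we have $z=0$ and $\xi=\nabla^Rf$, which can be any element of $\mathfrak{sl}_2^\alpha$. The same holds at the conjugates of $s$. So Lemma~\ref{l:local} applies and gives condition~2) of Lemma~\ref{l:nonzero}. Hence $\mathcal C\ne0$.

\emph{Conclusion.} By Corollary~\ref{c:A}, $Y$ has no log-canonical chart unless $G$ is of type $A$. Together with Lemma~\ref{l:chart} and \cite[Theorem~1.6]{GV}, this proves Part~1 of Theorem~\ref{t:other} and the equivalences in Theorem~\ref{t:dual}.

Finally, suppose that $\dim G$ log-canonical functions generate $\C(G)$. By Lemma~\ref{l:torus}, $\C(G)$ is then purely transcendental over its field of Casimirs $\C(G)^G$. By \cite[Theorem~0.2]{CKPR}, this extension is not even stably purely transcendental unless $G$ is of type $A$, $C$ or $G_2$. \qed

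\subsection{Proof of Part 2 of Theorem~\ref{t:other}}
Here conjugation is replaced by the action $\Theta\mapsto k\Theta k^T$ of $\GL_4$ on bilinear forms. The Galois group will be the Weyl group of type $B_2$.

\emph{Casimirs.} Write $X=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in Y=\SL_8$ in $4\times4$ blocks. Let $J$ be the antidiagonal matrix with alternating entries $\pm1$. On the relevant diagonal blocks, $\gamma_r(a)=a$ and $\gamma_c(b)=-Jb^TJ^{-1}$. Other normalizations of the root vectors differ by translations by $H$.

By \eqref{e:pair}, a Hamiltonian field has the form
\begin{equation}\label{e:field}
\dot X=Xb_+-a_+X=Xb_--a_-X,\qquad(a_+,a_-)\in\g_r^*,\quad(b_+,b_-)\in\g_c^*.
\end{equation}
By \eqref{e:span}, $a_+,b_+$ are block upper triangular and $a_-,b_-$ are block lower triangular. Let $a$ be the upper left block of $a_+$, and $b$ the lower right block of $b_+$. By isotropy, modulo scalars, the lower right block of $a_-$ is $a$ and the upper left block of $b_-$ is $-Jb^TJ^{-1}$.

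It follows that $\{\det B=0\}$ and $\{\det C=0\}$ are Poisson divisors. On their complement $Y'$ put
\[
P=B^{-1}A,\quad Q=C^{-1}D,\quad M_1=B(1-PQ),\quad M_2=C(1-QP),\quad\Theta=M_1(M_2J)^T.
\]
There are two factorizations
\begin{equation}\label{e:fact}
X=\begin{pmatrix}1&AC^{-1}\\0&1\end{pmatrix}\begin{pmatrix}0&M_1\\C&0\end{pmatrix}\begin{pmatrix}1&Q\\0&1\end{pmatrix}
=\begin{pmatrix}1&0\\DB^{-1}&1\end{pmatrix}\begin{pmatrix}0&B\\M_2&0\end{pmatrix}\begin{pmatrix}1&0\\P&1\end{pmatrix}.
\end{equation}
They give $\dot M_1=M_1b-aM_1$ and $\dot M_2J\in-M_2Jb^T-aM_2J+\C M_2J$. Therefore
\begin{equation}\label{e:theta}
\dot\Theta\in-(a\Theta+\Theta a^T)+\C\Theta.
\end{equation}
So the coefficients of the characteristic polynomial of $u:=\Theta^{-T}\Theta$ are Casimirs. Moreover, $(P,Q,M_1,\Theta)$ identifies $Y'$ with the hypersurface $\det(1-QP)=\det\Theta$ in $\mathrm{Mat}_4^2\times\GL_4^2$. The map $\Theta$ is a submersion where $Q\ne0$.

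\emph{The covering.} Let $\tY$ consist of pairs of a point of $Y'$ and a full flag in $\C^4$ with $\Theta(F_i,F_{4-i})=0$ for all $i$. In an adapted basis, the Gram matrix $(\theta_{ij})$ vanishes for $i+j\le4$. Put $\lambda_1=\theta_{14}/\theta_{41}$ and $\lambda_2=\theta_{23}/\theta_{32}$. The operator $u$ preserves the flag and has eigenvalues $\lambda_1^{-1},\lambda_2^{-1},\lambda_2,\lambda_1$.

Locally over the flag variety, in a frame of determinant one, $\tY$ is given by
\[
\det(1-QP)=\lambda_1\lambda_2(\theta_{41}\theta_{32})^2.
\]
So $\tY$ is smooth and irreducible. The map $(\lambda_1,\lambda_2):\tY\to(\C^*)^2$ is smooth, and its fibers are irreducible because $\det(1-QP)$ is not a square.

Let $Y^\circ\subset Y'$ be the set where $u$ has distinct eigenvalues, and let $\tY^\circ$ be its preimage. Condition~1) of Lemma~\ref{l:nonzero} follows as before. Eigenvectors of $u$ are $\Theta$-orthogonal unless their eigenvalues are mutually inverse. So $\tY^\circ\to Y^\circ$ is a Galois covering, generated by $\lambda_1,\lambda_2$, whose group $W(B_2)$ permutes and inverts the $\lambda_i$.

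Adapted eigenbases with $\theta_{41}=\theta_{32}=1$ form a $(\C^*)^2$-bundle over $\tY^\circ$. If $k\in\GL_4$ denotes the eigenbasis, the total space is open in
\[
\{(P,Q,M_1,k,\lambda_1,\lambda_2):\det(1-QP)(\det k)^2=\lambda_1\lambda_2\}.
\]
Eliminating $\lambda_2$, we see that it is open in an affine space. So $\Pic\tY^\circ$ is generated by the eigenline bundles, on which $W(B_2)$ acts by signed permutations. Thus $\mathcal C$ is zero or the reflection representation.

\emph{Nonvanishing of $\mathcal C$.} Put $\Theta_S=\begin{pmatrix}0&S\\1&0\end{pmatrix}$ for $S\in\GL_2$. Let $\Sigma_0$ be the union of the $\GL_4$-orbits of the forms $\Theta_{\lambda1}$ with $\lambda\ne0,\pm1$. The tangent space to the orbit at $\Theta_{\lambda1}$ consists of the matrices $\begin{pmatrix}*&\lambda K\\K^T&*\end{pmatrix}$, so the $\Theta_S$ form a transversal slice. The stabilizer contains the matrices $\diag(k,k^{-T})$, which act on $S$ by conjugation. Hence the normal space to $\Sigma_0$ is the adjoint representation of a subalgebra $\mathfrak{sl}_2\subset\mathfrak{sl}_4$ of the stabilizer.

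Let $\Sigma$ be the closure of a component of $\Theta^{-1}(\Sigma_0)$ that dominates $\Sigma_0$. On the slice, $\lambda_1^{\pm1},\lambda_2^{\pm1}$ are the eigenvalues of $S^{\pm1}$. So the Casimir $\delta=(\lambda_1+\lambda_1^{-1}-\lambda_2-\lambda_2^{-1})^2$ has order $2$ along $\Sigma$, and it has no zeros on $Y^\circ$. For $\Theta_{\lambda1}$, every line in $F_2=\langle e_1,e_2\rangle$ extends uniquely to an admissible flag with this $F_2$. This gives a projective line in the fiber of $\tY\to Y$.

It remains to produce the vector fields of Lemma~\ref{l:local}. Fix a general $X\in\Sigma$ and $a\in\mathfrak{sl}_4$ with $a\Theta+\Theta a^T=0$. Conjugate $\diag(a,0)$ and $\diag(0,a)$ by the leftmost factors of the first and second factorization in \eqref{e:fact}, respectively. This gives $(a_+,a_-)\in\g_r^*$ with
\[
X^{-1}a_+X=\begin{pmatrix}0&*\\0&M_1^{-1}aM_1\end{pmatrix},\qquad
X^{-1}a_-X=\begin{pmatrix}M_2^{-1}aM_2&0\\ *&0\end{pmatrix}.
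\]
The relation $a\Theta+\Theta a^T=0$ is equivalent to $M_2^{-1}aM_2=\gamma_c(M_1^{-1}aM_1)$. So this pair lies in $\g^*_c$.

Apply the Poisson bivector to the right-invariant $1$-form given by $a_+-a_-$. The resulting field has the form \eqref{e:field} with this constant pair $(a_+,a_-)$, and it vanishes at $X$. By \eqref{e:theta}, it is tangent to $\Sigma$ and acts on the normal space as $-a$. Lemmas~\ref{l:local} and~\ref{l:nonzero} give $\mathcal C\ne0$. As $W(B_2)$ is not of type $A$, Corollary~\ref{c:A} completes the proof. \qed

\section{Proof of Proposition~\ref{p:crit}}\label{s:crit}
\paragraph{The variables.} Let $d=\dim Y$, and let $E_1,\dots,E_k$ be the prime divisors in $Y\setminus V$. Since $\Pic Y=0$, there are functions $x_i$ with $\operatorname{div}x_i=E_i$. Complete them by a basis $x_{k+1},\dots,x_d$ of $\C[Y]^*/\C^*$. Together they form a basis of $\C[V]^*/\C^*$, so they are log-canonical coordinates on $V$. Let $\Omega$ be their matrix.

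The volume form $\mathrm{vol}=\bigwedge_jd\log x_j$ is, up to a constant, inverse to the top power of the Poisson bivector. Hence it has no zeros on $Y$, and its poles form the degeneracy locus of the bivector.

Fix $i\le k$. Let $\mathcal S_i=\C[x_j^{\pm1}:j\ne i]$, and let $\mathfrak p_i\subset\mathcal S_i$ be the prime ideal of functions vanishing on $E_i$. For $j\ne i$, the field $x_j^{-1}v_{x_j}$ is regular at the generic point of $E_i$ and multiplies $x_i$ by a constant. So $\mathfrak p_i$ is a Poisson ideal of $\mathcal S_i$. Since $\Omega$ is nondegenerate, its radical on the lattice $\{m:m_i=0\}$ has rank at most one. Lemma~\ref{l:torus} leaves two cases.

\emph{Case $\mathfrak p_i=0$.} The order of $f\in\C[V]$ along $E_i$ is the lowest power of $x_i$ in $f$, and $\mathrm{vol}$ has a pole along $E_i$. We declare $x_i$ frozen. The units $x_{k+1},\dots,x_d$ are also frozen, and only they are inverted in the ground ring.

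\emph{Case $\mathfrak p_i=(y_i-c_i)$, where $c_i\in\C^*$, $y_i=x^{b_i}$, and $b_i$ generates the radical.} We declare $x_i$ mutable. Complete $y_i$ to monomial coordinates $y_i,z_1,\dots,z_{d-2}$ of $\mathcal S_i$. The function $w=(y_i-c_i)/x_i$ is regular at the generic point of $E_i$, and
\[
\mathrm{vol}=\pm y_i^{-1}\,dx_i\wedge dw\wedge d\log z_1\wedge\cdots\wedge d\log z_{d-2}.
\]
So $\mathrm{vol}$ has no pole along $E_i$. As it has no zero either, $w,z_1,\dots,z_{d-2}$ are algebraically independent on $E_i$.

Write $f\in\C[V]$ as $\sum_jf_jx_i^j$ with $f_j=(y_i-c_i)^{n_j}f_j'$ and $f_j'\in\mathcal S_i\setminus\mathfrak p_i$, omitting zero terms. Then $f=\sum_jx_i^{j+n_j}w^{n_j}f'_j$. Terms with equal $j+n_j$ contain different powers of $w$, so they cannot cancel on $E_i$. Therefore
\begin{equation}\label{e:reg}
f\text{ has no pole along }E_i\iff(y_i-c_i)^{-j}\text{ divides }f_j\text{ for all }j<0.
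\end{equation}

\paragraph{The exchange matrix.} Order the mutable indices first, and let $\mathbf B$ have rows $b_i$. By construction $\mathbf B\Omega=[\Delta\ 0]$ with $\Delta=\diag(\delta_i)$, and $\delta_i\ne0$ because $\Omega$ is nondegenerate. So $\mathbf B$ has full rank.

Choose the signs of the $b_i$ so that all $\delta_i$ lie in one open half-plane. Skew-symmetry of $\mathbf B\Omega\mathbf B^T$ gives $\delta_ib_{ji}=-\delta_jb_{ij}$. If $b_{ij}\ne0$, then $\delta_i/\delta_j$ is real, hence positive. So $\diag(|\delta_i|^{-1})$ skew-symmetrizes the principal part of $\mathbf B$. The resulting cluster structure is compatible by (C2).

\paragraph{Completeness.} Since the $b_i$ are linearly independent, we can rescale the $x_j$ so that all $c_i=-1$. Then the exchange binomial $x_ix_i'$ is $y_i-c_i$ times a monomial, and it is divisible by no variable.

The ring $\C[Y]$ consists of the $f\in\C[V]$ with no pole along any $E_i$. By the first case, the absence of poles along the frozen $E_i$ means that $f\in\mathcal L(\mathbf x)$. For such $f$ and a mutable $i$, condition \eqref{e:reg} means that $f\in\mathcal L(\mathbf x_i')$. By (C1), $\C[Y]$ is the upper cluster algebra. \qed

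\begin{corollary}\label{c:extra}
In the cluster structure just constructed:
\begin{enumerate}[1)]
\item The variables $x_1,\dots,x_k$ are irreducible, and each mutable $x_i$ is coprime with $x_i'$;
\item The number of frozen variables is the rank of the group of units, modulo constants, on the symplectic locus of $Y$;
\item Any torus action on $Y$ that preserves $V$ induces a global toric action.
\end{enumerate}
\end{corollary}
\begin{proof}
The divisor of $x_i$ is prime, and $x_i'$ is a monomial in the other variables times $w$, so it does not vanish on $E_i$. The degeneracy locus is the union of the frozen $E_i$. A torus preserving $V$ rescales the $x_j$ and preserves each $E_i$. It therefore preserves $\mathfrak p_i$ and fixes $y_i$, so (C3) applies.
\end{proof}

\section{The cluster structure on $\hG$}\label{s:pos}
\subsection{Preliminary identities}
We use the calculus of $2$-forms familiar from character varieties; see \cite{Me,CGGS}. For $G$-valued functions set
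\[
(g_1|g_2):=\tfrac12\langle g_1^{-1}dg_1\wedge dg_2\,g_2^{-1}\rangle,\qquad(g_1|\cdots|g_k):=\sum_{j<k}(g_1\cdots g_j|g_{j+1}).
\]
The following rules are immediate from the definition and the invariance of the form.
\begin{enumerate}[(F1)]
\item $(\cdots|g_i|\cdots|g_j|\cdots)=(\cdots|g_i\cdots g_j|\cdots)+(g_i|\cdots|g_j)$.
\item $(g_2^{-1}|g_1^{-1})=-(g_1|g_2)$ and $(g|g^{-1})=0$. A word with at most one nonconstant entry is zero.
\item If $b,b'$ take values in the same group $B_\pm$, then $(b|b')=(b_0|b_0')$.
\end{enumerate}
In particular, with $U=gbg^{-1}$,
\begin{equation}\label{e:conj}
(kg|b|(kg)^{-1})=(g|b|g^{-1})+(k|U|k^{-1}).
\end{equation}

\subsection{The Poisson structure}
The $2$-form $\omega_0:=(g|b|g^{-1})$ on $G\times B_-$ is the quasi-Hamiltonian form of \cite{Bo}. It descends to $\hG$: for a variable $n\in N_-$, rules (F1)--(F3) give
\[
(gn|n^{-1}bn|n^{-1}g^{-1})=\omega_0-(n^{-1}|b|n)=\omega_0.
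\]
We turn it into a Poisson structure by an algebraic version of the twists in \cite{Al,AKM}. Write $U$ for $\Phi$. For $a\in\mathfrak d$ define the $1$-form
\[
\sigma_a:=\tfrac12\langle a_+,dU\,U^{-1}\rangle+\tfrac12\langle a_-,U^{-1}dU\rangle.
\]
Substitution gives
\begin{equation}\label{e:sigma}
2\sigma_a(a'\cdot U)=\langle a_+,\Ad_Ua'_-\rangle-\langle a'_+,\Ad_Ua_-\rangle-\langle a,a'\rangle_{\mathfrak d}.
\end{equation}
For $\xi\in\g$, let $\hat\xi$ be the vector field on $\hG$ generated by $g\mapsto e^{-t\xi}g$. Then $d\Phi(\hat\xi)=(\xi,\xi)\cdot U$. Taking $k=e^{-t\xi}$ in \eqref{e:conj} and extracting the $dt$-component at $t=0$, we get
\begin{equation}\label{e:moment}
\iota_{\hat\xi}\,\omega_0=-\sigma_{(\xi,\xi)}.
\end{equation}

\begin{lemma}\label{l:ker}
At every point of $\hG$, $\ker\omega_0\cap\ker d\Phi=0$.
\end{lemma}
\begin{proof}
By $G$-invariance, consider a vector $v=(\zeta,\dot b)$ at $(1,b)\in G\times B_-$. If $d\Phi(v)=0$, then $\dot b=b\zeta-\zeta b$, so $\Ad_b\zeta-\zeta\in\mathfrak b_-$. The form $\omega_0$ vanishes on $\{1\}\times B_-$. So for $\eta\in\mathfrak b_-$, \eqref{e:moment} gives
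\[
\omega_0(v,(0,\eta b))=\tfrac12\langle\zeta+\Ad_b\zeta,\eta\rangle.
\]
If $v\in\ker\omega_0$, then $\zeta+\Ad_b\zeta\in\mathfrak n_-$. The two conditions give $\zeta\in\mathfrak b_-$, and then $\zeta\in\mathfrak n_-$. So $v$ is tangent to the $N_-$-orbit.
\end{proof}

On $\Phi^{-1}(G^\dagger)$, write locally $U=u_+^{-1}u_-$ with $(u_+,u_-)\in G^*$, and set
\[
\omega:=\omega_0-(u_+^{-1}|u_-).
\]
Suppose that $d\Phi(v)=a\cdot U$ with $a\in\g^*$. Then $du_\pm(v)=u_\pm a_\pm$, and comparison with \eqref{e:sigma} gives
\begin{equation}\label{e:iota}
\iota_v\omega=\iota_v\omega_0+\sigma_a.
\end{equation}
In particular, $\omega$ is a well-defined algebraic form.

\begin{proposition}\label{p:pi}
There is a regular bivector $\hat\pi_{\bbg}$ on $\hG$ that is nondegenerate exactly on $\Phi^{-1}(G^\dagger)$ and satisfies $\iota_{v_f}\omega=-df$ there. The map $\Phi$ pushes it to $\pi^\dagger_{\bbg}$.
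\end{proposition}
\begin{proof}
Let $\mathcal E=\{(v,a)\in T\hG\oplus\g^*:d\Phi(v)=a\cdot U\}$. We have $\mathfrak d\cdot U=T_UG$, and the diagonal of $\mathfrak d$ lands in the image of $d\Phi$. So $\mathcal E$ is a vector bundle of rank $\dim\hG$. Define
\[
\kappa:\mathcal E\to T^*\hG,\qquad\kappa(v,a)=\iota_v\omega_0+\sigma_a.
\]
By \eqref{e:moment} and \eqref{e:sigma},
\[
\kappa(v,a)(\hat\xi)=\sigma_{(\xi,\xi)}(a\cdot U)+\sigma_a((\xi,\xi)\cdot U)=\langle\xi,a_--a_+\rangle.
\]
If $\kappa(v,a)=0$, then $a$ is diagonal, so $a=0$, and $v=0$ by Lemma~\ref{l:ker}. Thus $\kappa$ is an isomorphism.

Define $\hat\pi_{\bbg}:T^*\hG\to T\hG$ by $\kappa(v,a)\mapsto-v$. It is invertible exactly where $\g^*\to T_UG$ is injective. There it is inverse to $-\omega$ by \eqref{e:iota}, so it is skew-symmetric everywhere.

For a function $f$ on $G$, take $z$ and $\xi$ as in \eqref{e:dag}, and let $a=(R_+z,R_-z)$. Then $(\hat\xi,a)\in\mathcal E$ and
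\[
\kappa(\hat\xi,a)=-\sigma_{(\nabla^Rf,\nabla^Lf)}=-d(\Phi^*f).
\]
So the Hamiltonian field of $\Phi^*f$ is $\hat\xi$, which projects to $v_f$.
\end{proof}

The Jacobi identity will follow from Proposition~\ref{p:log}.

\subsection{The map $\hQ$}
For $U\in B_+B_-$ write $U=cm=psm$ with $p\in N_+$, $s\in H$, $m\in N_-$. Put $\rho=\rho(U)$ and $n=m\rho$. Then $\rho=\tilde\gamma^*(n)$ and $\mathcal Q(U)=\rho^{-1}cn$.

\begin{lemma}\label{l:open}
The maps $\mathcal Q:B_+B_-\to G$ and $\hQ:\hG_0\to\hG$ are open embeddings.
\end{lemma}
\begin{proof}
By Zariski's main theorem it suffices to prove injectivity, and it suffices to do so for $\mathcal Q$. If $\mathcal Q(U)=\mathcal Q(U')$, then $k=n'n^{-1}\in N_-$ satisfies $\tilde\gamma^*(k)c=c'k$.

Let $\Gamma\subset\Pi$ be the smallest subset whose Levi subgroup contains $k$, and put $\Gamma'=\gamma^{-1}(\Gamma\cap\Gamma_2)$. Then $k=c'^{-1}\tilde\gamma^*(k)c$ lies in the parabolic subgroup of $\Gamma'$ containing $B_+$. As $k\in N_-$, it lies in the Levi subgroup of $\Gamma'$. Hence $\Gamma\subset\Gamma'$, that is, $\Gamma\subset\Gamma_1$ and $\gamma(\Gamma)\subset\Gamma$. Nilpotency forces $\Gamma=\emptyset$. So $n=n'$, and then $U=U'$.
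\end{proof}

The next lemma lifts \cite[Proposition~1.4]{GV} to $\hG$.

\begin{lemma}\label{l:Q}
The image of $\mathcal Q$ lies in $G^\dagger$, and $\hQ^*\omega=\omega_0-(c|m)-\theta$, where $\theta$ is a $2$-form with constant coefficients in $d\log s$.
\end{lemma}
\begin{proof}
Locally write $s=e^{-\eta}$ and put $h_\pm=\exp(R_\pm\eta)$, so that $s=h_+^{-1}h_-$. The endomorphism $\gamma_s=\Ad_s\circ\tilde\gamma$ of $N_+$ is nilpotent. So $q=\cdots\gamma_s^2(p^{-1})\gamma_s(p^{-1})p^{-1}$ is defined, and it satisfies $q^{-1}\gamma_s(q)=p$.

By \eqref{e:span}, the pairs $(v_+,v_-):=(h_+q,h_-\tilde\gamma(q))$ and $(\rho,n)$ lie in $G^*$, and $v_+^{-1}v_-=c$. Thus $\mathcal Q(U)=u_+^{-1}u_-$ with $u_+=v_+\rho$ and $u_-=v_-n$.

Since $\g^*$ is isotropic, $(v_+|\rho)=(v_-|n)$. Grouping the word $(\rho^{-1}|v_+^{-1}|v_-|n)$ in two ways, we get
\[
(u_+^{-1}|u_-)=(\rho^{-1}|c|n)+\theta,\qquad\theta:=(v_+^{-1}|v_-)=(h_+^{-1}|h_-).
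\]
Here we used (F3) for $v_\pm\in B_+$. Grouping $(\rho^{-1}|c|m|\rho)$ in two ways and using $(m|\rho)=0$, we get
\[
(\rho^{-1}|U|\rho)=(\rho^{-1}|c|n)-(c|m).
\]
By \eqref{e:conj}, $\hQ^*\omega_0=\omega_0+(\rho^{-1}|U|\rho)$. Subtracting $(u_+^{-1}|u_-)$ gives the claim.
\end{proof}

\subsection{Log-canonicity of the chart}
For $2$-forms on $V_0$, write $\equiv$ for equality modulo forms with constant coefficients in logarithmic coordinates. A regular map $V_0\to H$ is a translate of a homomorphism. So by (F3), any word of regular maps $V_0\to B_+$ is $\equiv0$, and the same holds for $B_-$. By (F1), a block that is $\equiv0$ can be replaced with any other such block having the same product.

\begin{lemma}\label{l:word}
Let $e=\mathsf x_{j_1}(t_1)\cdots\mathsf x_{j_k}(t_k)$ for a reduced word of $w\in W$, and let $\bar w$ be any representative of $w$. Then $e=b_1\bar wb_2$ with regular $B_-$-valued functions $b_1,b_2$ of $t\in(\C^*)^k$, and $(b_1|\bar w|b_2)\equiv0$. The same holds with $\mathsf x,B_-$ replaced by $\mathsf y,B_+$.
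\end{lemma}
\begin{proof}
The choice of representative is immaterial. For $k=1$, the factorization takes place in $\SL_2$, and a $2$-form in one variable vanishes.

For the inductive step, let $e=b_1\bar wb_2$ and $e'=\mathsf x_j(t)=b_3\bar s_jb_4$, where $ws_j$ is longer than $w$. Since $(e|e')=0$, we have $(b_1|\bar w|b_2|b_3|\bar s_j|b_4)\equiv0$. Write $b_2b_3=\mathsf y_j(t')b'$ with $b'\in B_-\cap\bar s_jB_-\bar s_j^{-1}$. Both $k_1=\bar w\mathsf y_j(t')\bar w^{-1}$ and $k_2=\bar s_j^{-1}b'\bar s_j$ lie in $B_-$. Replacing blocks, we obtain
\[
0\equiv(b_1|\bar w|\mathsf y_j(t')|b'|\bar s_j|b_4)=(b_1|k_1|\bar w|\bar s_j|k_2|b_4)\equiv(b_1k_1|\bar w\bar s_j|k_2b_4).\qedhere
\]
\end{proof}

\begin{proposition}\label{p:log}
The bivector $\hat\pi_{\bbg}$ is Poisson, and $V_{\bg}$ is a log-canonical chart on which it is nondegenerate.
\end{proposition}
\begin{proof}
By Lemmas~\ref{l:open} and~\ref{l:Q}, $V_{\bg}$ is an open torus in $\Phi^{-1}(G^\dagger)$. It suffices to show that $\omega_0-(c|m)\equiv0$ on $V_0$. Indeed, $\omega$ then has constant coefficients on $V_{\bg}$, so it is closed and its inverse is log-canonical.

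On $V_0$ we have $g\in B_+$ and $U=gX$, where $X=bg^{-1}=c'm$ and $c'=g^{-1}c\in B_+$. By (F1),
\[
\omega_0=(g|X)+(b|g^{-1}),\qquad(c|m)\equiv(g|c'|m)=(g|X)+(c'|m).
\]
So we must show that $(b|g^{-1})\equiv(c'|m)$. Modulo $\equiv$, neither side changes if an $H$-valued factor is moved across the bar. We may therefore use any regular factorizations of $X$ in $B_-B_+$ and in $B_+B_-$.

Apply Lemma~\ref{l:word} to \eqref{e:chart}, writing $e=b_1\bar w_0^{-1}b_2$ with $b_j\in B_-$, and $y=c_1\bar w_0^{-1}c_2$ with $c_j\in B_+$. Then
\begin{align*}
(y|h|e|\bar w_0)&\equiv(yhb_1\,|\,\bar w_0^{-1}b_2\bar w_0)\equiv(b|g^{-1}),\\
(y|h|e|\bar w_0)&\equiv(c_1\,|\,\bar w_0^{-1}c_2he\,\bar w_0)\equiv(c'|m).\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{t:pos}}
Propositions~\ref{p:pi} and~\ref{p:log} give the Poisson structure. Apply Proposition~\ref{p:crit} to $V_{\bg}\subset\hG$. Together with Corollary~\ref{c:extra}, it gives Parts~2 and~4 and the full rank of the exchange matrix.

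\emph{Toric action.} The element $(k,h)\in H_{\bg}\times H$ acts by $(X,\tau)\mapsto(hXk^{-1},\tau)$. So the action preserves $V_0$ and has finite kernel. It commutes with $\hQ$, because $\tilde\gamma^*$ commutes with conjugation by $H_{\bg}$. By Corollary~\ref{c:extra}, it induces a global toric action of rank $k_{\bg}+\ell$. This is Part~3. The weight vectors lie in $\ker\mathbf B$, so there are at least $k_{\bg}+\ell$ frozen variables.

\emph{Frozen variables.} By Corollary~\ref{c:extra} and Proposition~\ref{p:pi}, it remains to show that the units on $\Phi^{-1}(G^\dagger)$ have rank at most $k_{\bg}+\ell$.

The complement of $\hG_0$ is cut out by the $\ell$ principal generalized minors of $U$ that define $B_+B_-$. In the chart $B_-B_+\times H$, they are units times the corresponding irreducible minors of $X$. They vanish on no component of the complement of this chart, since every such component contains points with $U=1$. So they define distinct prime divisors. Hence every unit on $\hG_0$ is a constant times $\tau^\lambda s^\mu$, with $\lambda,\mu\in X^*(H)$.

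Let $\psi$ be a unit on $\Phi^{-1}(G^\dagger)$. By Lemma~\ref{l:Q}, we may normalize it so that $\hQ^*\psi=\tau^\lambda s^\mu$. Then $\psi\tau^{-\lambda}=\Phi^*\psi_0$, where $\psi_0=(\mathcal Q^{-1})^*s^\mu$. Since $\Phi$ is surjective, $\psi_0$ is a unit on $G^\dagger$.

For $\alpha\in\Gamma_1$, let $\iota_\alpha,\iota_{\gamma(\alpha)}:\SL_2\to G$ be root homomorphisms matched by $\gamma$. The pair $(\iota_\alpha,\iota_{\gamma(\alpha)})$ takes values in $G^*$. So $k\mapsto\psi_0(\iota_\alpha(k)^{-1}\iota_{\gamma(\alpha)}(k))$ is a unit on $\SL_2$, hence a constant. Take $k$ diagonal. Since $\mathcal Q$ fixes $H$ pointwise, we get
\[
\langle\mu,\alpha^\vee-\gamma(\alpha)^\vee\rangle=0,\qquad\alpha\in\Gamma_1.
\]
These $|\Gamma_1|$ conditions are independent because $\gamma$ is nilpotent. So $\mu$ lies in a lattice of rank $k_{\bg}$, and $(\lambda,\mu)$ lies in a lattice of rank $k_{\bg}+\ell$. This proves Part~1. \qed

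\end{document}
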